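\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\Pee}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zb}{\mathcal Z_{\rm b}}
\newcommand{\Zw}{\mathcal Z_{\rm w}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Cardy}{Cardy}

\title{Poisson-Voronoi percolation in the hyperbolic plane\\ with large intensities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the critical probability of Poisson-Voronoi percolation in the hyperbolic plane equals $1/2-(a_c+o(1))\lambda^{-3/8}$ as the intensity $\lambda$ tends to infinity, where $0<a_c<\infty$. The main step is a comparison between curved and flat geometry that holds throughout the near-critical window. It also extends Cardy's formula, recently obtained for Euclidean Voronoi percolation, to every smooth Riemannian surface.
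\end{abstract}

\section{Introduction and statement of main results}

Take a Poisson process of intensity $\lambda$ on the hyperbolic plane $\Hy$ of curvature $-1$. Colour its Voronoi cells independently, black with probability $p$ and white otherwise. Let $p_c(\lambda)$ be the infimum of those $p$ for which an unbounded black cluster has positive probability.

Benjamini and Schramm~\cite{BS01} introduced this model. They proved that $0<p_c(\lambda)<1/2$, and that there are infinitely many unbounded black clusters exactly when $p_c<p<1-p_c$. They conjectured that $p_c(\lambda)\to1/2$ as $\lambda\to\infty$, and that $p_c$ is strictly increasing. Hansen and M\"uller proved the first conjecture~\cite{HM22}, and showed that $p_c(\lambda)\sim\pi\lambda/3$ as $\lambda\to0$~\cite{HM24}. We determine the asymptotics at the other end of the critical curve.

\begin{theorem}\label{thm:main}
There is a constant $0<a_c<\infty$ such that
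\[ p_c(\lambda)=\tfrac12-a_c\,\lambda^{-3/8}+o(\lambda^{-3/8})\qquad\text{as }\lambda\to\infty. \]
\end{theorem}

Thus the non-uniqueness phase has width $(2a_c+o(1))\lambda^{-3/8}$. It also follows that $p_c(t\lambda)>p_c(\lambda)$ for each fixed $t>1$ and all large $\lambda$. We do not prove the monotonicity conjecture itself.

Our method applies to any smooth metric. A \emph{quad} is an embedded copy of $[0,1]^2$, and it is \emph{crossed} if a black path inside it joins its left and right sides. A quad $Q$ on a Riemannian surface is conformally equivalent to a Euclidean rectangle, and $\Cardy(Q)$ denotes the value of Cardy's formula for that rectangle.

\begin{theorem}\label{thm:cardy}
Consider Poisson-Voronoi percolation with intensity $\lambda$ per unit area on a complete smooth Riemannian surface, with $p=1/2$ or, more generally, $p=1/2+o(\lambda^{-3/8})$. For every quad $Q$, the probability that $Q$ is crossed tends to $\Cardy(Q)$ as $\lambda\to\infty$.
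\end{theorem}

Benjamini and Schramm~\cite{BS98} proved that crossing probabilities are asymptotically unaffected by a conformal change of the metric when the Poisson process is kept fixed. They conjectured the same for a change of the density of the process. Their theorem and Theorem~\ref{thm:cardy} together give this \emph{density invariance} in dimension two, for smooth positive densities.

Both of our theorems take as an input the Euclidean scaling limit from the recent preprints~\cite{O1,O2,O3}. Section~\ref{sec:inputs} states what we use.

\medskip
{\bf Related work.} B\"uhler, Dembin, Radhakrishnan and Severo~\cite{BDRS} extended the convergence of $p_c(\lambda)$ to its Euclidean value to a wide class of manifolds in all dimensions. As far as we know, the order of $1/2-p_c(\lambda)$ in $\Hy$ was not known.

In the Euclidean plane, Bollob\'as and Riordan~\cite{BR} proved that $p_c=1/2$, Tassion~\cite{Tas} proved box-crossing estimates, and Vanneuville~\cite{V1,V2} developed the analogue of Kesten's near-critical theory~\cite{Kes}. Cardy's formula for the homogeneous Euclidean model is proved in~\cite{O1}. The preprint~\cite{O2} identifies the near-critical limit with that of the triangular lattice, which was constructed by Garban, Pete and Schramm~\cite{GPS18}, and~\cite{O3} finds the width of the critical window. The last of these controls the effect of inserting a point at $p=1/2$, by colour symmetry and a spectral computation. Our estimate for the effect of a change of geometry (Proposition~\ref{prop:edge}) has a different proof, and holds also at $p\ne1/2$.

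\medskip
{\bf Sketch of the main ideas used in the proof.} The Euclidean correlation length is of order $\lambda^{-1/2}|p-1/2|^{-4/3}$. One expects black clusters to profit from the exponential growth of $\Hy$ once this length reaches the radius of curvature, that is, when $1/2-p$ is of order $\lambda^{-3/8}$. So we must understand the model in a disk of radius one, which contains of order $\lambda$ cells and is far from flat. A direct coupling with the Euclidean model only works in disks whose radius is a negative power of $\lambda$.

We approximate the metric by surfaces made of flat triangles of side $s$, and pass from mesh $2s$ to mesh $s$ by changing one edge length at a time. There are $s^{-2}$ edges, each changes by a fraction $O(s)$, and each is pivotal with probability $O(s^{1+\alpha})$. The total effect is therefore small, provided that changing one edge by a fraction $\eta$ has an effect $O(\eta)$ on the nearby connections, \emph{uniformly in the number of cells}.

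This Lipschitz estimate is the heart of the paper. Changing an edge length amounts to cutting the surface along a few arcs and regluing it with a small rigid displacement $t$, like a Volterra dislocation in an elastic body. The four-arm argument of Schramm and Smirnov~\cite{SS} shows that such a cut matters with probability at most $t^c$, which is far too weak. However, the surface is flat, so the position of the cut is immaterial. We can therefore split a displacement $Kt$ among $K$ disjoint cuts. A $K$-th finite difference in $t$ vanishes unless \emph{all} these cuts matter, and they do so independently. Hence high differences are very small, and Marchaud's argument~\cite{Mar} turns this into a Lipschitz bound.

Finally, we relate percolation in $\Hy$ to whether connection probabilities decay more slowly than $e^{-\text{distance}}$. We show that their decay rate increases strictly with $(1/2-p)\lambda^{3/8}$, uniformly in $\lambda$. This yields the constant $a_c$.

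\medskip
{\bf Structure of the paper.} Section~\ref{sec:prelim} sets up notation and lists the Euclidean results we need. Sections~\ref{sec:glue}--\ref{sec:comp} prove the comparison between curved and flat geometry. Theorem~\ref{thm:cardy} is deduced in Section~\ref{sec:cardy}, and Theorem~\ref{thm:main} in Sections~\ref{sec:rates} and~\ref{sec:final}. Section~\ref{sec:further} lists some open problems.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Voronoi percolation for a metric on the plane}

Throughout, $\lambda$ is large, $o(1)$ refers to $\lambda\to\infty$, and
\[ p(a):=\tfrac12-a\lambda^{-3/8},\qquad \eps:=\lambda^{-1/2}\log\lambda. \]
Magnifying the plane by $1/r$ turns $(\lambda,a)$ into $(\lambda r^2,ar^{3/4})$. We write $B(x,r)$ for an open Euclidean disk and $\Ann(x;r,R)$ for a closed annulus.

A \emph{metric} is a piecewise smooth Riemannian metric $g$ on $\R^2$ with $\Lambda^{-1}|v|\le|v|_g\le\Lambda|v|$. The distance $d_g$ is defined using curves that meet the discontinuities of $g$ finitely often. Constants $C,c>0$ may depend on $\Lambda$ and on a bound for $|a|$, but not on $\lambda$ or on the metric. Our auxiliary metrics may require a larger $\Lambda$, which is harmless. We call $g$ \emph{flat} on a set if it is locally isometric to the Euclidean plane there. We call it \emph{$\delta$-uniform} on a set if $|v|_{g(x)}\le(1+\delta)|v|_{g(y)}$ for all $v$ and all $x,y$ in the set.

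All models are built from one Poisson process $\Pi$ of intensity $\lambda$ on $\R^2\times(0,\infty)\times(0,1)$. A point $(x,u,u')$ gives a \emph{nucleus} at $x$ if $u\le\sqrt{\det g(x)}$, and this nucleus is black if $u'\le p(a)$. With $\Zb,\Zw$ the sets of black and white nuclei, put
\begin{equation}\label{eq:omega}
\omega=\omega^a_g:=\{x: d_g(x,\Zb)<\min(d_g(x,\Zw),\eps)\}.
\end{equation}
This open set lies in the union of the black cells. Exchanging the colours defines the white set $\tilde\omega^a_g$, which has the law of $\omega_g^{-a}$. Whether $x\in\omega$ depends only on $g$ and $\Pi$ in $B(x,\Lambda\eps)$. In a given bounded region the truncation at $\eps$ has no effect, except with probability $e^{-c\log^2\lambda}$. Events increasing in $\omega^a_g$ are positively correlated, by the Harris inequality for Poisson processes~\cite{LP}. We write $\Pee_g,\Ee_g$ to indicate the metric.

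The \emph{two-cluster event} $\T(x;r,R)$ holds if $\omega\cap\Ann(x;r,R)$ has two distinct path components that meet both boundary circles. It implies the same event for any smaller annulus, round or not, that separates these circles.

In Sections~\ref{sec:local} and~\ref{sec:edge}--\ref{sec:comp} the \emph{colouring} $\omega$ may also be a triple $(\omega^a,\omega^{a'},\tilde\omega^{a'})$. Then $\T$ means that the event holds for some coordinate, and the relation $\sim_D$ below is imposed on every coordinate. The proofs are the same.

\subsection{Ingredients from Euclidean percolation}\label{sec:inputs}

Let $N_\delta$ be the expected number of pivotal sites for a crossing of the unit square, in critical site percolation on the triangular lattice of mesh $\delta$. The following statement combines the main theorems of~\cite{O2} and~\cite{O3}, whose common hypothesis is the main theorem of~\cite{O1}.

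\begin{theorem}[\cite{O1,O2,O3}]\label{thm:input}
There is $\kappa>0$ with the following property. For rational polygonal quads $Q_1,\dots,Q_n$ and reals $a_1,\dots,a_n$, the joint law of the events ``$Q_i$ is crossed at $p(a_i)$'' in Euclidean Voronoi percolation converges as $\lambda\to\infty$. The limit is the same as that for the triangular lattice, as $\delta\to0$, at the parameters $1/2-\kappa a_i/N_\delta$ in the monotone coupling.
\end{theorem}

Call the limit $\nu$, and its marginal at one parameter $\nu_a$. We use the following known facts about this limit of lattice percolation. The box-crossing and four-arm assumptions of~\cite{SS} hold in the near-critical window by~\cite{Kes,Nol}.

\begin{itemize}
\item[(N1)] Crossing probabilities are continuous in the quad and in $a$~\cite{SS,Kes}. By sandwiching, Theorem~\ref{thm:input} therefore holds for all quads, and along convergent sequences of quads and parameters.
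\item[(N2)] Let $V$ be a bounded domain and $\Gamma$ a finite union of paths of finite length with finitely many double points. The crossing event of a quad in $V$ can be approximated in $\nu_a$-probability by Boolean combinations of crossing events of quads in $V\setminus\Gamma$~\cite[Theorem 1.19]{SS}.
\item[(N3)] The law $\nu_0$ is conformally invariant and satisfies Cardy's formula~\cite{Smi,CN,GPS13}.
\item[(N4)] For bounded $a$, rectangles of bounded size and aspect ratio are crossed with probability bounded below. As $a\to\infty$, the crossing probability of a fixed rectangle tends to zero~\cite{Kes,Nol}.
\end{itemize}

We also need two arm estimates. There is $0<\alpha<1/2$ such that, for a constant metric and $\eps\le r<R\le1$,
\begin{equation}\label{eq:arms}
\Pee(\omega\text{ crosses }\Ann(x;r,R))\le C(r/R)^{\alpha},\qquad \Pee(\T(x;r,R))\le C(r/R)^{1+2\alpha}.
\end{equation}
Indeed, $\T$ forces four alternating arms, and at $p=1/2$ these are Vanneuville's bounds~\cite{V1,V2}; see also~\cite[Lemma 2.1]{O2}. By~\cite{V1} they persist up to the correlation length. That length is bounded below at $p(a)$, by~\cite[Theorem 1.11]{V1} and the fact that the critical four-arm probability to distance $R$ at unit intensity is of order $R^{-5/4}$~\cite{O3}. We fix this $\alpha$ and put $\beta:=\alpha/(2+2\alpha)$, so that
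\[ (1-\beta)(1+\alpha)=1+\alpha/2. \]

For $a<a'$, let $S(a,a')$ be the event that
\begin{itemize}
\item $\omega^{a'}$ crosses $R_1=[-9,-2]\times[-1,1]$ horizontally and $R_2=[-4,-3]\times[-2,2]$ vertically;
\item $\omega^{a}$ crosses $R_3=[-5,9]\times[-1,1]$ horizontally;
\item $\tilde\omega^{a'}$ crosses $R_4=[-1,1]\times[-9,9]$ vertically.
\end{itemize}

\begin{lemma}\label{lem:plus}
For $0\le a<a'\le1$ we have $\nu(S(a,a'))\ge c\,(a'-a)$.
\end{lemma}

\begin{proof}
Work on the lattice, with uniform labels $U_v$ and the two parameters $p'<p$. For a site $v\in[-\frac12,\frac12]^2$ and $t\in(p',p)$, let $G(v,t)$ be the following event, which does not involve $U_v$. At level $t$, two black arms join $v$ to the ends of $R_3$ inside $R_3$, and two white arms join $v$ to the ends of $R_4$ inside $R_4$. At level $p'$, the rectangles $R_1,R_2$ have their black crossings. Arm separation, near-critical stability and the FKG inequality for locally monotone events~\cite{Kes,Nol} give $\Pee(G(v,t))\ge c\delta^2N_\delta$.

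If $U_v\in(p',p)$ and $G(v,U_v)$ holds, then $S(a,a')$ holds, and $U_v$ is the level at which $R_3$ becomes crossed. So this happens for at most one $v$. Summing over $v$ gives probability at least $c(p-p')N_\delta=c\kappa(a'-a)$.
\end{proof}

\subsection{Local changes}\label{sec:local}

Let $D$ be an open disk. Write $\omega\sim_D\omega'$ if the two sets agree outside a compact subset of $D$, and the same pairs of points of $\partial D$ are joined by paths in $\omega\cap\overline D$ and in $\omega'\cap\overline D$. This is an equivalence relation, and it implies $\omega\sim_{D'}\omega'$ for $D'\supseteq D$. Rerouting paths inside the annulus shows that
\begin{equation}\label{eq:reroute}
\omega=\omega'\text{ outside }B(x,r)\ \text{ and }\ \T(x;r,R)\text{ fails}\quad\Longrightarrow\quad\omega\sim_{B(x,R)}\omega'.
\end{equation}
A \emph{$D$-functional} is a $[0,1]$-valued function of the colouring and of the restriction of $\Pi$ to the complement of $D$, which is invariant under $\sim_D$ in its first argument. Put
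\[ \Delta_D(g,g'):=\sup\{|\Ee_gf-\Ee_{g'}f|: f\text{ a $D$-functional}\}. \]

\begin{lemma}\label{lem:local}
If $g=g'$ outside $B(x,r)$, where $r\ge4\Lambda\eps$ and $R>4r$, then
\[ \Delta_{B(x,R)}(g,g')\le\Delta_{B(x,2r)}(g,g')\cdot\Pee_g(\T(x;4r,R)). \]
\end{lemma}

\begin{proof}
Let $f$ be a $B(x,R)$-functional, and condition on $\Pi$ outside $B(x,3r)$. This determines $\T(x;4r,R)$. If that event fails, $f$ has the same value for both metrics by~\eqref{eq:reroute}. In any case, $f$ is now a function of the colouring in $B(x,5r/2)$, which the conditioning does not affect, and of $\Pi$ in $\Ann(x;2r,3r)$, which determines the rest of the colouring. This function is a $B(x,2r)$-functional.
\end{proof}

To avoid boundary estimates we allow events to be relaxed slightly. A \emph{test family} is an increasing family of events $E(w)$, defined for small $w\ge0$, of one of three kinds.
\begin{itemize}
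\item A \emph{connection family}: a path in $\omega\cap U^w$ joins $S_1^w$ to $S_2^w$. Here $U,S_1,S_2$ are compact, the superscript denotes the closed $w$-neighbourhood, and $S_1^w\cap S_2^w=\emptyset$.
\item A finite intersection of connection families, possibly for different coordinates of $\omega$.
\item A \emph{two-cluster family}: $E(w)=\T(x;r+w,R-w)$.
\end{itemize}
The \emph{support} of the family up to $w$ is the union of the sets $U^w$, or the annulus $\Ann(x;r,R)$. A homeomorphism that moves points by at most $w$ maps $E(0)$ into $E(w)$.

\begin{lemma}\label{lem:relax}
Given a test family and finitely many disks of radius $b$ with disjoint closures, there is an event $E^*$ with $E(0)\subseteq E^*\subseteq E(2b)$ that is invariant under $\sim_D$ for each of these disks $D$.
\end{lemma}

\begin{proof}
For a connection family, add to each of $U,S_1,S_2$ the closed disks that meet it. A connecting path can be trimmed so that it meets the enlarged $S_1$ and $S_2$ only at its ends. Those ends then lie in none of the open disks, and every disk the path enters is contained in the enlarged $U$. This gives the invariance. Intersections are treated term by term. For a two-cluster family, enlarge the two components of the complement of the annulus in the same way.
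\end{proof}

We call $g$ and $g'$ \emph{$(w,\theta)$-close on a disk $B$} if
\[ \Pee_g(E(0))\le\Pee_{g'}(E(w))+\theta\quad\text{and}\quad\Pee_{g'}(E(0))\le\Pee_{g}(E(w))+\theta \]
for every test family whose support up to $w$ lies in $B$. Along a chain of metrics, both the \emph{margins} $w$ and the \emph{errors} $\theta$ add up.

\section{Proofs}

For dyadic $s$, consider the nested triangulations of $\R^2$ by equilateral triangles of side $s$. A metric is \emph{$s$-polyhedral} if it is constant on each triangle and the two triangles at an edge give it the same length. Such a metric is determined by its edge lengths, and it is flat away from the vertices. For a smooth metric $g$ and small $s$, let $g^s$ be the $s$-polyhedral metric in which the length of each edge is the $g$-distance between its ends. Our first goal is the following.

\begin{proposition}\label{prop:comp}
Let $g$ be a smooth metric whose derivatives of order at most four are bounded by $\Lambda$, and let $\gamma$ be its Lipschitz constant. Fix $w>0$ and a disk $B$ centred at $0$, and allow $C$ to depend on them.
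\begin{itemize}
\item[(a)] For all small dyadic $s$, the metrics $g$ and $g^s$ are $(w,Cs^{\alpha/2}+o(1))$-close on $B$.
\item[(b)] The metric $g$ and the constant metric $g(0)$ are $(w,C\gamma+o(1))$-close on $B$.
\end{itemize}
\end{proposition}

The proof is in Section~\ref{sec:comp}, after three preparatory sections.

\subsection{Gluing Euclidean charts}\label{sec:glue}

A sequence $(\omega_k)$ of random open sets is \emph{locally Euclidean} on an open set $W$ if the following two conditions hold.
\begin{itemize}
\item Its restrictions to any finitely many disjoint compact subsets of $W$ are independent for large $k$.
\item Each point of $W$ lies in a disk $V$, called a \emph{chart}, with uniformly bi-Lipschitz embeddings $\psi_k:V\to\R^2$ that converge uniformly. With probability tending to one in some coupling, $\psi_k(\omega_k\cap V)$ agrees in $\psi_k(V)$ with the Euclidean model of intensity $\lambda_k\to\infty$ and parameter $a_k\to a$.
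\end{itemize}
By (N1), the joint law of the crossings of quads in $V$ then converges. We call its limit the \emph{local limit}.

\begin{lemma}\label{lem:glue}
Let $(\omega_k)$ and $(\omega'_k)$ be locally Euclidean on $W$, with the same local limit near every point. Let $E$ be a connection family or a two-cluster family whose support up to $w>0$ lies in $W$. Then
\[ \limsup_k\Pee(\omega_k\in E(0))\le\liminf_k\Pee(\omega'_k\in E(w)). \]
\end{lemma}

\begin{proof}
All objects below lie in a fixed compact neighbourhood of the support.

First take finitely many quads, each in a common chart on which the local limits agree. We claim that the joint law of their crossings has the same limit for both sequences. Draw a square grid so fine that each square lies in such a chart. Apply (N2) in the chart of each quad, to the image of the grid. It approximates the crossing of that quad by a Boolean combination, the same for both sequences, of crossings of quads that avoid the grid lines. Within one square the limiting laws agree, and different squares are independent. The claim follows.

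We now show that finitely many small quads determine the connections. Choose scales $w\gg b\gg r\gg\delta'\gg\delta$, in this order. Divide the vertical lines with abscissa in $r\mathbb Z$ into \emph{intervals} of length $\delta$. Call a configuration \emph{good} if
\begin{itemize}
\item[(i)] no black path of height $b$ stays within distance $r$ of one line, and
\item[(ii)] neither $\T(z;\delta,\delta'/2)$ nor $\T(z;2\delta',r/2)$ holds for any point $z$ on a line.
\end{itemize}
A path violating (i) crosses $cb/r$ disjoint annuli, each crossed with probability at most $1/2$ by~\eqref{eq:arms}. For (ii), a union bound and~\eqref{eq:arms} give a failure probability at most
\[ Cr^{-1}\big(\delta^{-1}(\delta/\delta')^{1+2\alpha}+\delta'^{-1}(\delta'/r)^{1+2\alpha}\big)+o(1). \]
So both configurations are good with probability as close to one as we like.

A \emph{box} is a rectangle of the form $[ir,(i+1)r]\times[jb,(j+3)b]$ or $[ir,(i+2)r]\times[jb,(j+3)b]$. Two disjoint intervals on the vertical sides of a box are \emph{linked} if a black path in the box joins them. This is a quad crossing event. Define a graph $\mathcal G$ whose vertices are the intervals linked to an interval on a different line. Two vertices are adjacent if they are linked or within distance $\delta'$. By the claim, we can couple the two configurations so that they have the same graph with probability tending to one.

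Call a black point of a vertex $I$ \emph{long} if a black path leads from it to distance $\delta'/2$ from the midpoint of $I$. A good configuration has the following two properties.

(A) \emph{If a walk in $\mathcal G$ joins $I$ to $J$, then their long points are joined by black paths within distance $4b$ of the walk.} By the first part of (ii), the long points of one vertex are joined to each other. By the second part, so are those of two vertices within distance $\delta'$, since both vertices are connected to another line. If two linked vertices are further apart, the ends of the linking path are long.

For the second property, a \emph{passage} is a black path between neighbouring lines whose interior avoids the lines. Since $\omega$ is open, we may take all paths polygonal and in general position.

(B) \emph{The intervals containing the ends of the passages of a black path form a connected subgraph of $\mathcal G$.} By (i), each passage lies in a box and gives an edge. The part of the path from the start of one passage to the end of the next lies in a box of width $2r$, and has its ends on the vertical sides. So these two ends lie in equal or adjacent vertices.

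Suppose that $\omega,\omega'$ are good, have the same graph, and $\omega\in E(0)$. By (i), every subpath of diameter $2b$ contains a passage. For a connection family, (B) for $\omega$ and (A) for $\omega'$ therefore give $\omega'\in E(w)$.

For a two-cluster family, take crossings $P_1,P_2$ in distinct components for $\omega$. Apply (B) and (A) to subpaths that cross the annulus of $E(w/2)$. We obtain paths $P_1',P_2'$ in $\omega'$ that cross the annulus of $E(w)$, where $P_i$ and $P'_i$ contain long points of a common vertex $I_i$. If $\omega'\notin E(w)$, then $P'_1$ and $P'_2$ are joined in that annulus, and so are connected to the long points of both $I_1$ and $I_2$. Prolong the resulting path from $I_1$ to $I_2$ at each end by a passage starting in $I_i$; these exist because the $I_i$ are vertices. Now (B) for $\omega'$ and (A) for $\omega$ join $P_1$ to $P_2$ within distance $20b$ of the annulus of $E(w/2)$. This is a contradiction.
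\end{proof}

A flat annulus need not embed isometrically in the plane: it may surround a cone point, for instance. The four-arm bound still holds in such an annulus.

\begin{lemma}\label{lem:flat}
There is $\delta_0>0$ such that, if $\eps\le r<R\le1$ and $g$ is flat and $\delta_0$-uniform on $\Ann(x;r,R)$, then $\Pee_g(\T(x;r,R))\le C(r/R)^{1+\alpha}$.
\end{lemma}

\begin{proof}
Fix a large $M$. It suffices to find $\delta_0,C_1$ such that, for large $\lambda$,
\[ \Pee_g(\T(x;t/M,t))\le(8M)^{-1-\alpha} \]
whenever $C_1\eps\le t\le1$ and $g$ is flat and $\delta_0$-uniform on $\Ann(x;t/2M,2t)$. We can then multiply these bounds over the independent annuli given by $t=(8M)^{-i}R/2$.

Suppose there are counterexamples with $\delta_0\to0$, $t/\eps\to\infty$ and $\lambda\to\infty$. Move $x$ to $0$ and magnify by $1/t$. Along a subsequence, the parameters $at^{3/4}$ converge, and the metrics converge uniformly on $\Ann(0;1/2M,2)$ to a constant metric $g_\infty$. By flatness, each small disk in this annulus embeds isometrically in the Euclidean plane. These embeddings are uniformly bi-Lipschitz, so after normalisation a subsequence converges to an isometric embedding for $g_\infty$.

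Thus our sequence is locally Euclidean, with the same local limits as the model for $g_\infty$. By Lemma~\ref{lem:glue} and~\eqref{eq:arms}, the upper limit of the probabilities is at most $CM^{-1-2\alpha}$, with $C$ independent of $M$. For large $M$ this is a contradiction.
\end{proof}

\subsection{Changing the length of one edge}\label{sec:edge}

\begin{proposition}\label{prop:edge}
There is $\delta_1>0$ such that the following holds. Let $g$ be $s$-polyhedral, with $s\le1/4$, and $\delta_1$-uniform on $B(z,4s)$, where $z$ is the midpoint of an edge. Obtain $g'$ by multiplying the length of this edge by a factor in $[1-\eta,1+\eta]$, where $\eps/s\le\eta\le\delta_1$. Then
\[ \Delta_{B(z,3s)}(g,g')\le C\eta. \]
\end{proposition}

\begin{proof}
Rescale so that $s=1$. The range of dependence is then at most $\Lambda\eta$. We may assume that $\eta$ is smaller than any given constant. Let $D=B(z,3)$ and fix a $D$-functional $f$. Two triangles change. They have five edges, and four vertices which we call \emph{corners}.

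\smallskip
\emph{Step 1: cuts.} For each triangle $T$ choose orientation-preserving isometric embeddings $\iota_T,\iota'_T$ in the Euclidean plane, for $g$ and $g'$ respectively. Choose them with $|\iota_T-\iota'_T|\le C\eta$, and equal if $T$ does not change.

Let $e$ be one of the five edges, lying between $T$ and $T^*$. Its \emph{transition} is the rigid motion $R_e$ with $\iota_{T^*}=R_e\iota_T$ on $e$. The transition for $g'$ has the form $R_e\exp(-\eta X_e)$, where $X_e$ is an infinitesimal rigid motion of size at most $C$. Unfold $T\cup T^*$ using $\iota_T$ and $R_e^{-1}\iota_{T^*}$. Take Cartesian coordinates $(u,v)$ in which $e=[0,\ell]\times\{0\}$ and $T^*$ lies above $e$. The \emph{lens} of $e$ is $\{|v|<bu(\ell-u)\}$, where the constant $b$ is so small that each lens lies in its two triangles and the five lenses are disjoint.

For a function $\varphi$ on the lens, the map $y\mapsto\exp(\varphi(y)X_e)y$ pulls the Euclidean metric back to the metric that gives a vector $\xi$ at $y$ the length
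\begin{equation}\label{eq:cut}
|\xi+d\varphi(\xi)X_e(y)|.
\end{equation}
So~\eqref{eq:cut} is flat when $d\varphi$ is small, and it equals $g$ wherever $\varphi$ is locally constant.

Fix an integer $K\ge2/(\alpha\beta)$, and put $N=2^{K-1}$. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small $t\ge\eta$ and $1\le j\le N$, put
\[ \rho:=t^{1-\beta},\qquad \varphi_j(u,v):=t\,\chi\Big(\frac{\delta_1}{t}\Big(v-\frac{j}{2N}\,bu(\ell-u)\Big)\Big). \]
To make the \emph{$j$-th cut of size $t$} at $e$ is to use~\eqref{eq:cut} with $\varphi=\varphi_j$ on the part of the lens where $\rho<u<\ell-\rho$ and $d\varphi_j\ne0$. This changes the metric by a factor $1+O(\delta_1)$, in a strip of width $t/\delta_1$. It preserves flatness except at the two ends of the strip, its \emph{tips}. For small $t$ the strips are disjoint. We fix $\delta_1$ so small that all metrics in this proof are $\delta_0$-uniform on $D$. From now on, constants may depend on $\delta_1$ and $K$.

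For $\sigma\subseteq\{1,\dots,N\}$, let $g_{t,\sigma}$ be obtained from $g$ by making the cuts $j\in\sigma$ at all five edges. Continue the chart $\iota_T$, from the part of $T$ outside the lenses, isometrically across the lens of $e$. The continuation is $y\mapsto\exp(\sum_{j\in\sigma}\varphi_j(y)X_e)y$. So the transition of $g_{t,\sigma}$ across $e$ is
\begin{equation}\label{eq:transition}
R_e\exp(-|\sigma|tX_e).
\end{equation}
Put $G(t):=\Ee_{g_{t,\{1\}}}f$ and $G(0):=\Ee_gf$.

\smallskip
\emph{Step 2: only the total displacement matters.} We claim that
\begin{equation}\label{eq:total}
|\Ee_{g_{t,\sigma}}f-G(|\sigma|t)|\le Ct^{1+\alpha/2},\qquad|\Ee_{g'}f-G(\eta)|\le C\eta^{1+\alpha/2}.
\end{equation}
By~\eqref{eq:transition}, each inequality compares two metrics $h,h'$ with the same transitions; in the second we take $t=\eta$. Remove the disks of radius $C\rho$ about the corners, which contain all tips. What remains of a triangle $T$ and its lenses has isometric charts $\psi_T,\psi'_T$ for $h,h'$, obtained by continuation as above. They are bi-Lipschitz and differ by $O(t)$, while the remaining lenses have width at least $c\rho\gg t$.

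Hence $\Psi:=(\psi'_T)^{-1}\psi_T$ is defined on $T$ outside slightly larger disks, and it moves points by $O(t)$. These definitions agree on common edges because the transitions agree. The same construction gives an inverse. So $\Psi$ is a homeomorphism, locally isometric from $h$ to $h'$, between the complements of sets lying within $C\rho$ of the corners. It is the identity outside the two changed triangles and the lenses.

Couple the nuclei by $\Psi$, leaving $\Pi$ unchanged outside $D$. Then $\Psi$ carries one colouring to the other, except within $C\rho$ of the corners. After deleting these neighbourhoods from both colourings we therefore obtain $\sim_D$-equivalent sets. By~\eqref{eq:reroute}, a deletion preserves the equivalence class unless $\T(y;C\rho,1/3)$ holds at some corner $y$. By Lemma~\ref{lem:flat}, this has probability at most $C\rho^{1+\alpha}=Ct^{1+\alpha/2}$. This proves~\eqref{eq:total}.

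\smallskip
\emph{Step 3: different cuts matter independently.} Make the $j$-th cut at $e$ gradually, on $\rho<u<u_0$, increasing $u_0$ from $\rho$ to $\ell-\rho$ in steps of length about $t$. Two consecutive colourings agree outside a disk $B(y,Ct)$ about the moving tip $y$. Let $d=c_1\min(u_0,\ell-u_0)$. If $c_1$ is a small enough constant, the regions swept out by the disks $B(y,2d)$ are disjoint for different pairs $(e,j)$.

Let $B_j$ be the event that $\T(y;Ct,d)$ holds at some step, for one of the five edges. It depends only on $\Pi$ in the regions belonging to $j$, and not on which other cuts are present. So $B_1,\dots,B_N$ are independent. If $B_j$ fails then, by~\eqref{eq:reroute}, adding $j$ to $\sigma$ does not change the value of $f$, for any $\sigma$.

The annulus $\Ann(y;Ct,d)$ is flat except possibly at the stationary tip. Omitting a range of radii of bounded ratio leaves at most two flat annuli with independent colourings. Lemma~\ref{lem:flat} thus bounds the probability for one step by $C(t/d)^{1+\alpha}$. Hence
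\[ \Pee(B_j)\le C\sum_{n\ge0}\Big(\frac{t}{\rho+nt}\Big)^{1+\alpha}\le C(t/\rho)^\alpha=Ct^{\alpha\beta}. \]
Take disjoint sets $\sigma,\sigma'\subseteq\{1,\dots,N\}$ of sizes $i$ and $K$. The alternating sum, over $\tau\subseteq\sigma'$, of the values of $f$ for the metrics $g_{t,\sigma\cup\tau}$ vanishes unless $B_j$ holds for all $j\in\sigma'$. That has probability at most $Ct^{\alpha\beta K}\le Ct^2$. Together with~\eqref{eq:total}, this gives a constant $t_0>0$ such that
\begin{equation}\label{eq:diff}
\Big|\sum_{n=0}^K(-1)^n\binom Kn G((i+n)t)\Big|\le Ct^{1+\alpha/2}\qquad(0\le i\le N-K,\ \eta\le t\le t_0).
\end{equation}

\smallskip
\emph{Step 4: Marchaud's argument.} Put $H_0:=G-G(0)$ and $H_j(t):=H_{j-1}(2t)-2^jH_{j-1}(t)$. Then $H_{K-1}(t)$ is a fixed linear combination of $G(0),G(t),\dots,G(Nt)$ that vanishes for polynomials of degree less than $K$. It is therefore a fixed combination of the differences in~\eqref{eq:diff}. So the bound
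\begin{equation}\label{eq:Hj}
|H_j(t)|\le Ct^{1+\alpha/2}\qquad(\eta\le t\le t_0)
\end{equation}
holds for $j=K-1$. Suppose it holds for some $j\ge1$. Iterate the identity $H_{j-1}(t)=2^{-j}(H_{j-1}(2t)-H_j(t))$ until the argument exceeds $t_0$. Since $G$ is bounded, we get
\[ |H_{j-1}(t)|\le Ct^j+C\sum_{n\ge0:\,2^nt\le t_0}2^{-jn}(2^nt)^{1+\alpha/2}. \]
For $j\ge2$ this is~\eqref{eq:Hj} for $j-1$. For $j=1$ it gives $|G(t)-G(0)|\le Ct$. Take $t=\eta$ and use the second inequality in~\eqref{eq:total}.
\end{proof}

\subsection{Changing the metric at the scale of the cells}

At the smallest scale we count nearly degenerate configurations of nuclei, in the spirit of the ``defects'' of~\cite{BS98}.

\begin{lemma}\label{lem:micro}
Let $h,h'$ agree outside a square of side $\eps$ centred at $z$, and let $D=B(z,50\Lambda\eps)$. Suppose that on $D$ both are within a factor $1+O(\eps)$ of the same constant metric. Then $\Delta_D(h,h')\le C\eps\log^8\lambda$.
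\end{lemma}

\begin{proof}
Make the constant metric Euclidean by a linear change of coordinates. Let $N_j$ be the $j\eps$-neighbourhood of the image of the square, and let $u=C\eps^2$ with $C$ large. We exclude the following events in $N_{20}$:
\begin{itemize}
\item[(1)] the two metrics have different nuclei;
\item[(2)] some disk of radius $\eps/10$ contains no nucleus;
\item[(3)] two nuclei are within distance $u$;
\item[(4)] four nuclei lie on the union of two concentric circles whose radii are at most $\eps$ and differ by at most $u$.
\end{itemize}
The first three have probabilities at most $C\lambda\eps^3$, $Ce^{-c\log^2\lambda}$ and $C\lambda^2\eps^2u^2$. The quadruples in (4) are parametrised by the centre, the two radii and four angles, so they form a set of volume at most $C\eps^7u$. Hence (4) has probability at most $C\lambda^4\eps^7u\le C\eps\log^8\lambda$. It remains to show that the colourings $\omega,\omega'$ are $\sim_D$-equivalent when none of these events occurs.

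Let $H(y)=d(y,\Zb)-d(y,\Zw)$, with Euclidean distances. In $N_{12}$, both colourings contain $\{H<-u\}$ and are contained in $\{H<u\}$. They agree outside $N_2$. Consider a path of $\omega$ in $N_8$ with its ends on $\partial N_8$. Join each end to its nearest black nucleus by an $h$-geodesic. These geodesics lie in $\omega$ and avoid $N_2$, so they also lie in $\omega'$. By symmetry, it suffices to show that two black nuclei joined in $\{H<u\}\cap N_{10}$ are joined in $\{H<-u\}\cap N_{12}$.

Follow the path through the Euclidean Voronoi tessellation of the black nuclei alone. Two consecutive cells, with nuclei $x,x'$, share an edge $e$ on which $H<u$ somewhere. Let $y$ minimise $H$ on $e\cap\overline{B(x,\eps)}$. Then $|y-x|<\eps/5$ because (2) is excluded.

Suppose that $H(y)\ge-u$. Since (4) is excluded, $y$ is not an end of $e$, and it has a unique nearest white nucleus $x''$. Since (3) is excluded, $y\ne x''$. So the derivative of $H$ along $e$ vanishes at $y$. This means that the direction from $y$ to $x''$ equals the direction to $x$ or its mirror image in $e$, which is the direction to $x'$. Then $x''$ is within $u$ of $x$ or $x'$, which is excluded.

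Thus $H(y)<-u$. By the triangle inequality, $H<-u$ on the segments from $y$ to $x$ and to $x'$. These segments form the required path.
\end{proof}

\subsection{The comparison}\label{sec:comp}

\begin{proof}[Proof of Proposition~\ref{prop:comp}]
\emph{Step 1: hybrids.} Let $r_0$ be a small constant, and $s_0$ the dyadic number in $[\sqrt\eps,2\sqrt\eps)$. For dyadic $s\in[s_0,r_0]$, a \emph{hybrid of level $s$} is an $s$-polyhedral metric in which every edge has either its $g^s$-length or its $g^{2s}$-length. Such a metric is within a factor $1+C\gamma s$ of $g$.

At mesh $s_0$ we need better coordinates. In normal coordinates at a vertex of a geodesic triangle of size $s_0$, the metric is Euclidean up to a factor $1+O(s_0^2)$. The opposite side, parametrised by $[0,1]$ at constant speed, is affine up to $O(s_0^3)$ in $C^1$. Coning from the vertex therefore maps the Euclidean triangle with the same side lengths to the geodesic triangle, isometrically on the sides and with distortion $1+O(s_0^2)$. Do this for all lattice triangles. We obtain a homeomorphism that moves points by $O(s_0^2)=O(\eps)$ and carries $g^{s_0}$ to a metric $\hat g$ within a factor $1+O(\eps)$ of $g$. In particular, $\hat g$ and $g^{s_0}$ are $(C\eps,0)$-close. A \emph{hybrid of level $\eps$} equals $g$ or $\hat g$ on each square of the grid $\eps\mathbb Z^2$.

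By Proposition~\ref{prop:edge} and Lemma~\ref{lem:micro}, two hybrids of level $s$ that differ in one edge or square, located at $z$, satisfy $\Delta_{B(z,Cs)}\le\theta_s$, where
\[ \theta_s:=C(\gamma s+\eps/s)\quad(s\ge s_0),\qquad\theta_\eps:=C\eps\log^8\lambda. \]

\smallskip
\emph{Step 2: switching.} Let $r$ be bounded, and suppose for now that all hybrids of all levels satisfy
\begin{equation}\label{eq:hyp}
\Pee(\T(y;r_1,r_2))\le C_*(r_1/r_2)^{1+\alpha}\qquad(y\in\R^2,\ \eps\le r_1<r_2\le r).
\end{equation}
Let $h,h'$ be hybrids of level $s$, and let $Cs\le b\le r$. Cover $B(x,2r)$ by disks of radius $b/2$. Split them into boundedly many classes, in each of which the concentric disks of radius $b$ have disjoint closures.

Treat the classes in turn. First replace the current event by the event $E^*$ that Lemma~\ref{lem:relax} gives for the larger disks. Then switch from $h$ to $h'$, one at a time, the edges or squares located in the smaller disks. By Lemma~\ref{lem:local} and~\eqref{eq:hyp}, each switch changes $\Pee(E^*)$ by at most $CC_*\theta_s(s/b)^{1+\alpha}$. There are $O((r/s)^2)$ switches in all. Taking $b=r(s/r)^\beta$, we find that $h$ and $h'$ are
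\[ \big(Cr(s/r)^\beta,\ CC_*\theta_s(r/s)^{1-\alpha/2}\big)\text{-close on }B(x,r). \]

Let $s_1$ be dyadic, with $\eps<s_1\le\min(r/C,r_0)$. Sum the last estimate along the chain $g,\hat g,g^{s_0},g^{2s_0},\dots$, using $s_0\ge\sqrt\eps$. It follows that every hybrid of level less than $s_1$ is close on $B(x,r)$ to $g^{\max(s_0,s_1)}$, with
\begin{equation}\label{eq:chain}
\text{margin }Cr(s_1/r)^\beta\quad\text{and error }CC_*\big(\gamma s_1^{\alpha/2}+\eps^{\alpha/4}\big).
\end{equation}

Next let $h$ be any $s_1$-polyhedral metric within a factor $1+\eta$ of $g(x)$ on $B(x,3r)$, where $\eps/s_1\le\eta\le c$. Switch its edges to their $g(x)$-lengths in the same way, with $b=Cs_1$. Proposition~\ref{prop:edge} alone, without~\eqref{eq:hyp}, shows that $h$ is close to $g(x)$ on $B(x,r)$, with
\begin{equation}\label{eq:last}
\text{margin }Cs_1\quad\text{and error }C(r/s_1)^2\eta.
\end{equation}

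\smallskip
\emph{Step 3: proof of~\eqref{eq:hyp}.} We show by induction over dyadic ranges of $r$ that all hybrids satisfy
\begin{equation}\label{eq:single}
\Pee(\T(x;r/M,r))\le\zeta:=(2M)^{-1-\alpha}\qquad(x\in\R^2,\ C_1\eps\le r\le r_0).
\end{equation}
The constants are chosen in the following order.
\begin{itemize}
\item By~\eqref{eq:arms}, choose $M$ so that $\Pee(\T(x;2r/M,r/2))\le\zeta/2$ for constant metrics, whenever $M\eps\le r\le1$.
\item Choose $M'$ so that, for the dyadic $s_1\in(r/2M',r/M']$, the margins in~\eqref{eq:chain} and~\eqref{eq:last} sum to at most $r/M$.
\item Choose $C_1$ so large that, for $r\ge C_1\eps$, the ratio $\eps/s_1$ is small and contributes at most $\zeta/4$ to the error in~\eqref{eq:last}.
\item Choose $C_*$ so that~\eqref{eq:single} at all scales in $[C_1\eps,r/2]$ implies~\eqref{eq:hyp} at scale $r$. This is possible by multiplying over independent annuli. For $r<2C_1\eps$ it just requires $C_*$ to be large.
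\end{itemize}
In the induction step we may therefore use~\eqref{eq:chain}. A hybrid of level at least $s_1$ is already $s_1$-polyhedral, and any other hybrid is replaced by an $s_1$-polyhedral metric using~\eqref{eq:chain}. Now apply~\eqref{eq:last} with $\eta=Cr_0+\eps/s_1$. The probability in~\eqref{eq:single} is at most
\[ \tfrac34\zeta+CM'^2r_0+CC_*\big(r_0^{\alpha/2}+\eps^{\alpha/4}\big). \]
This is at most $\zeta$ if $r_0$ is small and $\lambda$ is large, which completes the induction.

\smallskip
So~\eqref{eq:hyp} holds for $r=r_0$, and hence for every fixed $r$ with a larger $C_*$. Since $g$ is a hybrid, \eqref{eq:chain} gives (a). For (b), fix $s_1$ small in terms of $w$ and $B$. Combine~\eqref{eq:chain} with~\eqref{eq:last} for $\eta=C\gamma+\eps/s_1$. If $\gamma$ is too large for~\eqref{eq:last} to apply, there is nothing to prove.
\end{proof}

\subsection{Cardy's formula}\label{sec:cardy}

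\begin{proof}[Proof of Theorem~\ref{thm:cardy}]
Identify a neighbourhood of $Q$ with a planar domain. Extend the metric from a smaller neighbourhood to a metric $g$ on $\R^2$ as in Proposition~\ref{prop:comp}. It suffices to prove that
\[ \liminf\Pee_g(\omega\text{ crosses }Q)\ge\Cardy(Q). \]
Indeed, the same bound then holds for a white crossing between the other two sides. Such a crossing excludes a black one, and the two values of Cardy's formula sum to one.

Let $Q^+$ be a slightly longer and narrower quad than $Q$. Let $E$ be the connection family of its crossing, and take $w$ so small that $E(2w)$ implies a crossing of $Q$. For small dyadic $s$, the measurable Riemann mapping theorem gives a conformal homeomorphism $F$ from $(\R^2,g^s)$ to the Euclidean plane. Let $\omega'$ be the preimage under $F$ of the Euclidean model at $p=1/2$.

Away from the lattice vertices, both $\omega'$ and $\omega_{g^s}$ are locally Euclidean. They have the same local limits by (N3), since $a\to0$. By~\eqref{eq:arms}, a crossing of $Q^+$ in $\omega'$ avoids sufficiently small disks about the vertices, up to an arbitrarily small probability. Remove these disks from the domain of the connection, and apply Lemma~\ref{lem:glue} with a margin smaller than their radius. We get
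\[ \liminf\Pee_{g^s}(E(w))\ge\Cardy(F(Q^+)). \]
By Proposition~\ref{prop:comp}(a), the lower limit we want is at least $\Cardy(F(Q^+))-Cs^{\alpha/2}$. The identity from $g$ to $g^s$ is $(1+Cs)$-quasiconformal, so this tends to $\Cardy(Q^+)$ as $s\to0$. Finally let $Q^+\to Q$.
\end{proof}

For $a\ne0$, the same argument compares different intensities.

\begin{corollary}\label{cor:transfer}
Let $g$ be as in Proposition~\ref{prop:comp}. For fixed $a$, every connection family $E$ and every $w>0$,
\[ \limsup_{\lambda\to\infty}\Pee_g(E(0))\le\liminf_{\lambda\to\infty}\Pee_g(E(w)). \]
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:comp}(a), it suffices to prove this for $g^s$. Each small dyadic annulus about a vertex is covered by boundedly many Euclidean charts. By (N4) and the Harris inequality, it contains a white circuit with probability bounded below. So we may again discard small disks about the vertices. Now apply Lemma~\ref{lem:glue} to two arbitrary sequences of intensities.
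\end{proof}

\subsection{Connection rates in the hyperbolic plane}\label{sec:rates}

From now on $\omega^a$ and $\tilde\omega^a$ are defined in $\Hy$, as in~\eqref{eq:omega}. Let $\bar\omega^a$ be the complement of $\tilde\omega^a$. The union of the black cells lies between $\omega^a$ and $\bar\omega^a$. In a compact region, with probability $1-o(1)$, the set $\bar\omega^a$ is that union and $\omega^a$ is its interior. They then have the same connections up to arbitrarily small margins, because almost surely only three cells meet at each vertex. Our results for metrics on $\R^2$ apply on compact subsets of the Poincar\'e disk.

Magnifying $\Hy$ by $1/\varrho$ gives the metric $|dz|/(1-\varrho^2|z|^2/4)$, whose Lipschitz constant on $B(0,30)$ is $O(\varrho^2)$ for small $\varrho$. Proposition~\ref{prop:comp}(b) therefore gives the following.
\begin{itemize}
\item[$(*)$] The magnified model is $(w,C\varrho^2+o(1))$-close on $B(0,20)$ to the Euclidean model with parameter $a\varrho^{3/4}$. Here $C$ depends only on $w$ and on a bound for $|a|\varrho^{3/4}$.
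\end{itemize}
By $(*)$ and (N4), small rectangles are crossed with probability bounded below. By the Harris inequality, the same holds for paths or circuits of either colour in any fixed corridor or annulus. We use this freely. Constants remain uniform for large $\lambda$ and bounded $a$.

Use coordinates $(x,y)$ on $\Hy$, where $y$ is the signed distance to a fixed geodesic, the \emph{axis}, and $x$ is the position of the nearest point on it. Let $L_t$ be the geodesic $\{x=t\}$. A \emph{tube} of length $t$ is an isometric copy of $[0,t]\times[-R,R]$. Let $v_R(t)$ be the probability that $\omega^a$ crosses it lengthwise. Independence, and gluing by a transversal crossing, give
\begin{equation}\label{eq:tube}
v_R(s+t+1)\le v_R(s)v_R(t),\qquad v_R(s+t-1)\ge c_Rv_R(s)v_R(t)\qquad(s,t\ge1).
\end{equation}
By Fekete's lemma there is a bounded rate $m_R=m_R(\lambda,a)$ with $v_R(t)\asymp e^{-m_Rt}$, where the implied constants depend on $R$.

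The next lemma is Lyons' second moment argument for trees~\cite{Lyo}.

\begin{lemma}\label{lem:second}
Suppose that $m_R<1$. Fix a point and a half-circle of directions at it. With positive probability, for every $t$, some tube of length $t$ starting at this point in one of these directions is crossed. In particular, black percolates. If $m_R\le1/2$, the probability is at least a constant depending on $R$.
\end{lemma}

\begin{proof}
Let $Y_t$ be the measure of the set of directions whose tube is crossed, so that $\Ee Y_t=\pi v_R(t)$. If two directions make an angle $\phi$, the part of one tube beyond $x=\log(1/\phi)+C_R$ is at distance at least one from the other tube. So both are crossed with probability at most $C_Rv_R(t)^2\phi^{-m_R}$. Integrating gives $\Ee Y_t^2\le C_R(1-m_R)^{-1}(\Ee Y_t)^2$. Hence the decreasing events $\{Y_t>0\}$ have probability bounded below. Only finitely many cells meet a bounded set, so on their intersection some cluster is unbounded.
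\end{proof}

A \emph{barrier at $k$} is the event that, for every $Y$, the white set $\tilde\omega^a$ contains a path in $\{|x-k|\le1\}$ from $y=-Y$ to $y=Y$. It prevents $\bar\omega^a$ from joining $L_{k-1}$ to $L_{k+1}$.

\begin{lemma}\label{lem:barrier}
There is $R$ such that, if $a\to0$ as $\lambda\to\infty$, then $m_R(\lambda,a)\le1/2$ for large $\lambda$. For $a\ge0$ and large $\lambda$, a barrier has probability at least $c$.
\end{lemma}

\begin{proof}
A tube is conformally equivalent to $[0,t]\times[-h,h]$, where $h=\arctan\sinh R\uparrow\pi/2$ as $R\to\infty$. Cardy's formula for this rectangle is $\exp(-\pi t/(6h)+o(t))$ as $t\to\infty$. Fix $R$ with $\pi/(6h)<1/2$. By the proof of Theorem~\ref{thm:cardy}, there is $t$ such that $c_Rv_R(t)\ge e^{-(t-1)/2}$ for large $\lambda$. Then~\eqref{eq:tube} gives $m_R\le1/2$.

For $a\ge0$ we have $\tilde\omega^a\supseteq\tilde\omega^0$, and the latter has the law of $\omega^0$. Apply Lemma~\ref{lem:second} to it at the points $(k,\pm Y_0)$, with the directions pointing away from the axis. If $Y_0$ is a large constant, all these tubes lie in $\{|x-k|\le1,\ |y|\ge1\}$. Add white circuits around the disks of radius $R$ about the two points, and a white path along $L_k$ between these disks. The Harris inequality finishes the proof.
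\end{proof}

Let $\tau(t)$ be the probability that $\omega^a$ joins two closed unit disks whose centres are at distance $t$. Gluing with a circuit gives $\tau(s+t)\ge c\,\tau(s)\tau(t)$ for $s,t\ge4$. So the limit
\[ m=m(\lambda,a):=-\lim_{t\to\infty}t^{-1}\log\tau(t) \]
exists and is bounded, and
\begin{equation}\label{eq:tau}
\tau(t)\le Ce^{-mt}.
\end{equation}
If $m<1$, then $c\,\tau(t)>e^{-t}$ for some $t$. This remains true when the connection is confined to a large enough disk. Concatenating such connections along the axis gives $m_R<1$ for some $R$. By Lemma~\ref{lem:second},
\begin{equation}\label{eq:mone}
p(a)<p_c(\lambda)\quad\Longrightarrow\quad m(\lambda,a)\ge1.
\end{equation}

We will cover $L_0$ and $L_t$ by unit disks centred at $(0,i)$ and $(t,j)$, for $i,j\in\mathbb Z$. The distance $d_{ij}$ between these centres satisfies $\cosh d_{ij}=\cosh i\cosh j\cosh t-\sinh i\sinh j$. Hence
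\begin{equation}\label{eq:dist}
d_{ij}\ge t+|i|+|j|-C\qquad(t\ge1).
\end{equation}

\begin{proposition}\label{prop:strict}
For $0\le a<a'$ there is $c>0$ such that, for large $\lambda$, if $m(\lambda,a)\ge1$ then $m(\lambda,a')\ge m(\lambda,a)+c$.
\end{proposition}

\begin{proof}
Write $m\le m'$ for the two rates. Let $q(t)$ be the probability that $\omega^a$ joins $L_0$ to $L_t$. We have $q(s+t+1)\le q(s)q(t)$ and $q(t)\ge\tau(t+2)$, so $q(t)\ge e^{-m(t+1)}$. By~\eqref{eq:tau} and~\eqref{eq:dist}, also $q(t)\le Ce^{-mt}$. For the same reason, paths with an end outside $\{|y|\le R'\}$ contribute at most $Ce^{-R'}e^{-mt}$.

So for a large constant $R'$, with probability at least $ce^{-mt}$ there is a \emph{central crossing}: a path in the slab between $L_0$ and $L_t$ that joins them and has both ends in $\{|y|\le R'\}$. The same holds for $a'$ and $m'$.

By $(*)$ and Lemma~\ref{lem:plus}, the event $S(a,a')$ in the magnified coordinates, relaxed by $w=1/10$, has probability at least
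\[ c(a'-a)\varrho^{3/4}-C\varrho^2-o(1). \]
Fix $\varrho$ so small that this is bounded below. Let $S_k$ be the copy of this event centred at $(k,0)$ and aligned with the axis. Let $T=R'+4$. For $2T\le k\le t-2T$, we extend the crossings in $S_k$ by three events. Rectangles here refer to the magnified coordinates at $(k,0)$.
\begin{itemize}
\item $H_1$: the set $\omega^{a'}$ has a central crossing from $L_0$ to $L_{k-T}$, and a circuit about $(k-T,0)$ at distance between $R'$ and $R'+1$. A path in a narrow corridor along the axis joins this circuit to a vertical crossing of $[-8.5,-7.5]\times[-2,2]$.
\item $H_2$: the corresponding event on the right for $\omega^a$, with a central crossing from $L_{k+T}$ to $L_t$.
\item $H_3$: the set $\tilde\omega^{a'}$ crosses $[-2,2]\times[7.5,8.5]$ and its mirror image horizontally. These crossings are continued to arbitrarily large $|y|$ inside $\{|x-k|\le1\}$, as in Lemma~\ref{lem:barrier}.
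\end{itemize}
By the Harris inequality, their probabilities are at least $ce^{-m'k}$, $ce^{-m(t-k)}$ and $c$.

Let $F_k:=S_k\cap H_1\cap H_2\cap H_3$. Condition on the nuclei in $[-7,7]^2$, which do not affect the $H_i$. Group the requirements of $F_k$ according to whether they concern $\omega^{a'}$, $\omega^a$ or $\tilde\omega^{a'}$. Outside the square, the three groups depend on disjoint regions, and within each group the Harris inequality applies. Hence
\[ \Pee(F_k)\ge\Pee(S_k)\,\Pee(H_1)\,\Pee(H_2)\,\Pee(H_3)\ge ce^{-mt}e^{-(m'-m)k}. \]

On $F_k$, the set $\omega^a$ joins $L_0$ to $L_t$. The set $\omega^{a'}$ joins $L_0$ to $L_{k-T}$, but not to $L_{k+1}$, because there is a barrier. So the events $F_k$ with $k\in2T\mathbb N$ are disjoint, and their probabilities sum to at most $q(t)\le Ce^{-mt}$. Letting $t\to\infty$ gives $\sum_{n\ge1}e^{-2T(m'-m)n}\le C$. Thus $m'-m\ge c$.
\end{proof}

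The next statement passes from one sequence of intensities to all large intensities.

\begin{proposition}\label{prop:sub}
Let $a\ge0$ and $\mu>1$. If $m(\lambda,a)\ge\mu$ for arbitrarily large $\lambda$, then $p_c(\lambda)\ge p(a)$ for all large $\lambda$.
\end{proposition}

\begin{proof}
Define $\bar\tau,\bar q$ like $\tau,q$, but for $\bar\omega^a$. All upper limits below are over all $\lambda\to\infty$.

Consider a connection between two unit disks at distance $t$, confined to a fixed compact set. By Corollary~\ref{cor:transfer} and~\eqref{eq:tau}, its probability has upper limit at most $Ce^{-\mu t}$, where $C$ does not depend on the compact set. A circle of radius $R$ is covered by $Ce^R$ unit disks. So the probability that a unit disk is joined to distance $R$ has upper limit at most $Ce^{(1-\mu)R}$. Letting $R\to\infty$ removes the confinement, and gives $\limsup\bar\tau(t)\le Ce^{-\mu t}$ for each $t$.

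Independent barriers give $\bar\tau(t)\le Ce^{-ct}$, uniformly in large $\lambda$. By~\eqref{eq:dist} and dominated convergence,
\[ \limsup\bar q(t)\le\sum_{i,j}\limsup\bar\tau(d_{ij})\le Ce^{-\mu t}. \]
Fix $1<\mu'<\mu$. There is a $t$ with $\bar q(t)\le e^{-\mu'(t+1)}$ for all large $\lambda$. Independence of separated slabs then gives $\bar\tau(s)\le\bar q(s-2)\le Ce^{-\mu's}$ for all $s\geq 4$. So a unit disk is joined to distance $s$ with probability at most $Ce^{(1-\mu')s}$, which tends to zero. Hence black does not percolate.
\end{proof}

\subsection{The critical probability}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $a_\lambda:=(1/2-p_c(\lambda))\lambda^{3/8}$ and $a_c:=\liminf_{\lambda\to\infty}a_\lambda$.

Suppose that $a_c\le0$. Then there are $\lambda_k\to\infty$ and $a_k\to0$ with $p(a_k)<p_c(\lambda_k)$. This contradicts Lemmas~\ref{lem:barrier} and~\ref{lem:second}. So $a_c>0$.

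Next we show that $a_c<\infty$. Take a maximal $\varrho$-separated subset of $\Hy$, with $\varrho\le1$. Call one of its points \emph{bad} if $\bar\omega^a$ crosses the annulus of radii $\varrho$ and $4\varrho$ about it. An unbounded black cluster yields an infinite self-avoiding chain of bad points with steps at most $2\varrho$. Both the number of possible steps and the number of other points on whose state a given state depends are bounded uniformly in $\varrho$, once $\lambda$ is large. By the Peierls argument, there is an absolute constant $\zeta>0$ such that black does not percolate if points are bad with probability less than $\zeta$.

By (N4), choose $A$ so that the limiting Euclidean probability of crossing $\Ann(0;2,3)$ at parameter $A$ is less than $\zeta/2$. Then choose $\varrho$ so small that the error in $(*)$, for $a=A\varrho^{-3/4}$, is less than $\zeta/2$ for large $\lambda$. This gives $a_c\le A\varrho^{-3/4}<\infty$.

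Finally let $a_c<a<a'$. For arbitrarily large $\lambda$ we have $p(a)<p_c(\lambda)$, and so $m(\lambda,a)\ge1$ by~\eqref{eq:mone}. For these $\lambda$, Proposition~\ref{prop:strict} gives $m(\lambda,a')\ge1+c$. By Proposition~\ref{prop:sub}, we have $a_\lambda\le a'$ for all large $\lambda$. Since $a'>a_c$ was arbitrary, $a_\lambda\to a_c$.
\end{proof}

\section{Suggestions for further work}\label{sec:further}

Our proof gives no value for $a_c$. It suggests that $\kappa a_c$ depends only on the near-critical scaling limit.

\begin{problem}
Determine $\kappa a_c$.
\end{problem}

The differences in~\eqref{eq:diff} can be taken of any order. A version of Proposition~\ref{prop:edge} for derivatives might therefore settle the monotonicity conjecture of~\cite{BS01} for large intensities.

\begin{problem}
Show that $p_c$ is differentiable for large $\lambda$, with $p_c'(\lambda)\sim\frac38a_c\lambda^{-11/8}$.
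\end{problem}

Theorem~\ref{thm:cardy} concerns compact quads and smooth metrics. It would be natural to extend it to crossings between arcs of the ideal boundary of $\Hy$, as conjectured in~\cite{Ben}, and to densities that are only bounded above and below.

\end{document}
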